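# Global finite-energy weak solutions for Hookean dumbbell, Oldroyd-B and non-resistive MHD flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the Hookean dumbbell model on $\mathbb T^d$, $d\ge2$, for all initial data of finite energy and entropy. There is no centre-of-mass diffusion, no corotational assumption and no defect measure. The solutions lie in the full energy class, and their energy balance has a prescribed excess that can be made arbitrarily small. The proof also covers the Oldroyd-B model in renormalized form, incompressible Hookean viscoelasticity, and viscous non-resistive MHD with an a.e. nonzero initial field. For a dense set of data we obtain infinitely many solutions satisfying the sharp energy inequality.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\ge 2$ and $\nu>0$. We study
$$\partial_tu+\operatorname{div}(u\otimes u)-\nu\Delta u+\nabla p=\operatorname{div}\sigma,\qquad \operatorname{div}u=0,\tag{1.1}$$
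closed in one of three ways.

*Hookean dumbbells* ($\kappa>0$, $q\in\mathbb R^d$):
$$\partial_t\psi+u\cdot\nabla_x\psi+\operatorname{div}_q\big((\nabla u)q\,\psi\big)=\kappa\operatorname{div}_q(\nabla_q\psi+q\psi),\qquad \sigma=\int q\otimes q\,\psi\,dq.\tag{1.2}$$

*Oldroyd-B* ($\kappa>0$):
$$\partial_t\sigma+u\cdot\nabla\sigma=(\nabla u)\sigma+\sigma(\nabla u)^T-2\kappa(\sigma-I).\tag{1.3}$$

*Frozen-in fields* ($\kappa=0$):
$$\partial_tB^j+u\cdot\nabla B^j=(\nabla u)B^j,\qquad\operatorname{div}B^j=0,\qquad \sigma=\sum_{j=1}^NB^j\otimes B^j.\tag{1.4}$$
For $N=1$ this is viscous non-resistive MHD. For $N=d$ it is Hookean viscoelasticity, the $B^j$ being the columns of the deformation gradient.

In all three models the energy controls $\sigma$ only in $L^\infty_tL^1_x$. The stresses of approximate solutions may therefore concentrate, and the existence of global weak solutions for large data has been a long-standing open problem; see [3, 11, 15].

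### Previous results

For finitely extensible (FENE) springs, global weak solutions were constructed by Barrett and Süli [1] with centre-of-mass diffusion and by Masmoudi [19] without it. Superquadratic spring potentials with diffusion are treated in [2]. For Hookean springs, the best results I know are the following.

* **With diffusion in $x$, $d=2$.** Global solutions exist for (1.3) [4, 7], and for (1.2) with data more regular than the energy class [3, 11].
* **With diffusion in $x$, $d=3$.** Solutions of (1.2) are known only with an unidentified defect measure added to $\sigma$ [3, 11].
* **Without diffusion.** Lions and Masmoudi [18] treat the corotational modification of (1.3). For viscoelasticity there are global solutions near equilibrium [15, 17]. Related models have large-data solutions in a relaxed, energy-variational sense [22].
* **Convex integration.** Non-unique solutions have been built for hypoviscous elastodynamics [6] and for compressible Oldroyd-type systems [16]. These constructions give neither $u\in L^2_tH^1_x$ nor arbitrary initial data.

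### Results

*Admissible data* consist of a divergence-free $u_0\in L^2$ together with the following.

* For (1.2): $\psi_0\ge0$ with $\int\psi_0\,dq=1$ a.e. and $\iint\psi_0\log(\psi_0/M)<\infty$, where $M$ is the standard Gaussian density.
* For (1.3): a symmetric positive semidefinite $\sigma_0\in L^1$.
* For (1.4): divergence-free $B_0^j\in L^2$ with $\sum_j|B^j_0|^2>0$ a.e. In viscoelasticity this positivity follows from the usual constraint $\det(B_0^1,\dots,B_0^d)=1$.

A *global finite-energy weak solution* has
$$u\in C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1),\qquad 0\le\sigma\in C([0,\infty);L^1),$$
attains its data, and satisfies (1.1) in distributions. In addition:

* For (1.2), $0\le\psi\in C([0,\infty);L^1_{x,q})$, $\int\psi\,dq=1$, and (1.2) holds in distributions.
* For (1.4), $B^j\in C([0,\infty);L^2)$ and (1.4) holds in distributions.
* For (1.3), the product $(\nabla u)\sigma$ need not be integrable in the energy class. We require (1.3) along a.e. particle path, and hence in the renormalized form
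$$\partial_t\beta(\sigma)+\operatorname{div}(\beta(\sigma)u)=\beta'(\sigma):\big((\nabla u)\sigma+\sigma(\nabla u)^T-2\kappa(\sigma-I)\big)\quad\text{for all }\beta\in C^1_c.$$

For (1.3) and (1.4), put $\mathcal E=\frac12\|u\|_2^2+\frac12\int\operatorname{tr}\sigma$ and
$$\mathcal W(t)=\mathcal E(t)-\mathcal E(0)+\int_0^t\Big(\nu\|\nabla u\|_2^2+\kappa\int(\operatorname{tr}\sigma-d)\Big)ds.\tag{1.5}$$
For (1.2), put $\mathcal F=\frac12\|u\|_2^2+\iint\psi\log(\psi/M)$ and
$$\mathcal W(t)=\mathcal F(t)-\mathcal F(0)+\int_0^t\Big(\nu\|\nabla u\|_2^2+\kappa\iint\psi\,\big|\nabla_q\log(\psi/M)\big|^2\Big)ds.\tag{1.6}$$
Smooth solutions have $\mathcal W=0$. The Leray–Hopf energy inequality is $\mathcal W\le0$.

**Theorem 1.** *Take any of the three models and any admissible datum. Let $\delta:[0,\infty)\to[0,\infty)$ be continuous and strictly increasing, with $\delta(0)=0$. Then there is a global finite-energy weak solution with $\mathcal W(t)=\delta(t)$ for all $t\geq0$. In particular, every admissible datum has infinitely many global finite-energy weak solutions.*

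**Theorem 2.** *In the class of global finite-energy weak solutions, the following hold.*

*(a) For each model, every admissible datum and every $\vartheta>0$, there is a solution with $\mathcal W(t)\le\vartheta\nu\int_0^t\|\nabla u\|_2^2$ for all $t$. This is the Leray–Hopf inequality with the viscous dissipation multiplied by $1-\vartheta$.*

*(b) For each model, a dense set of admissible data have infinitely many solutions with $\mathcal W\le0$. Density refers to $L^2\times L^1$ for (1.2) and (1.3), and to $L^2\times L^2$ for (1.4).*

*(c) For (1.2), every admissible datum with $\int u_0=0$ and every $\varepsilon>0$, there is a solution with $\mathcal F(t)\le \mathrm e^{-\gamma t}(\mathcal F(0)+\varepsilon)$, where $\gamma=\min(8\pi^2\nu,2\kappa)$.*

We do not prove that *every* datum has a solution with $\mathcal W\le0$, which is the case $\vartheta=0$ of (a). Nor do we treat positive centre-of-mass diffusion.

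### Method

Our first step resembles that of Barrett and Süli [1]. They cut off the stretching in a way that preserves the exact cancellation between the drag term and the work of the stress, so that the energy and entropy bounds do not depend on the cut-off. Our cut-off acts on the rate of strain. It is an extra stress that is small in $L^\infty_tL^1_x$ and yet makes the flow bi-Lipschitz after time zero (Section 3).

In [1] the cut-off is removed by compactness. Here we instead turn the extra stress, and any defect, into true polymer stress (Sections 4 and 5). We apply two successive shears of size $k$ on slabs of volume fraction $k^{-4}$. Their contribution to $\|\nabla u\|_2^2$ is $O(k^{-2})$. Deformations multiply, however, so the shears create a stress of size $k^4$ on the slabs, whose mean is of order one.

This step is a form of convex integration. It borrows subsolutions and prescribed energy profiles from [10], concentrated stationary building blocks from [5, 9, 20], and the idea of solving the induction equation exactly by volume-preserving maps from [13] (see also [14]). Convex integration was used to prove existence for arbitrary data for the Euler equations in [21].

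## 2. The stress generated by a velocity field

We write $(\nabla u)_{ij}=\partial_ju_i$, $Du$ for its symmetric part, and $|\cdot|$ for the Frobenius norm. For symmetric $E$ we have $E+|E|I\ge0$, and $|E|\le\operatorname{tr}E$ if $E\ge0$. Adding a scalar multiple of $I$ to the stress in (1.1) changes only the pressure.

For mean-zero $v$, let
$$\mathcal Rv=2D\Delta^{-1}v-(\operatorname{div}\Delta^{-1}v)I.$$
Then $\mathcal Rv$ is symmetric, $\operatorname{div}\mathcal Rv=v$, and $\mathcal R:H^{-1}\to L^2$ is bounded.

Let $\mathcal U$ be the space of divergence-free fields in $L^2(0,T;H^1)$. We use three facts from DiPerna–Lions theory [12, 8].

* **(F1)** Each $u\in\mathcal U$ has a unique measure-preserving flow $X(t,s,\cdot)$, which is a.e. invertible and has the group property. We write $X_t=X(t,0,\cdot)$.
* **(F2)** If $u_n,u\in\mathcal U$ and $u_n\to u$ in $L^1_{t,x}$, then $\sup_t\operatorname{dist}(X_n(t,s,\cdot),X(t,s,\cdot))\to0$ in measure, for each $s$.
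* **(F3)** Let $f\in L^\infty_tL^2_x$ and $g\in L^1_{t,x}$. Then $\partial_tf+\operatorname{div}(fu)=g$ with datum $f_0$ if and only if $f(t,X_t)=f_0+\int_0^tg(s,X_s)\,ds$ a.e.

A fourth fact follows by approximating with Lipschitz functions.

* **(F4)** Let $K\subset L^1$ be compact. For measure-preserving maps $Y,Z$, we have $\sup_{f\in K}\|f\circ Y-f\circ Z\|_1\to0$ as $\int\operatorname{dist}(Y,Z)\to0$.

Until Section 6, fix admissible data $(u_0,\sigma_0)$ for (1.3) or (1.4), with energy $\mathcal E_0$. For $u\in\mathcal U$ and a.e. label $a$, the matrix $A(t,a)=\nabla u(t,X_t(a))$ is integrable in $t$. Let $F(t,s)=F(t,s,a)$ be the propagator, defined by $\partial_tF=AF$ and $F(s,s)=I$. Define
$$\Sigma(t)=\mathrm e^{-2\kappa t}F(t,0)\sigma_0F(t,0)^T+2\kappa\int_0^t\mathrm e^{-2\kappa(t-s)}F(t,s)F(t,s)^Tds,\qquad \sigma[u](t,X_t)=\Sigma(t).\tag{2.1}$$
This is the solution of (1.3) along particle paths. Formula (2.1) can be restarted from any time, and $\sigma[u](t)\neq0$ a.e. for $t>0$. If $\kappa=0$, we also define $B^j[u](t,X_t)=F(t,0)B_0^j$, so that $\sigma[u]=\sum_jB^j[u]\otimes B^j[u]$.

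**Lemma 3.**

*(a) If $u_n\to u$ in $\mathcal U$, then $\sup_{s,t}|F_n-F|\to0$ and $\sup_t|\Sigma_n-\Sigma|\to0$ in measure. The first assertion holds for labels taken at any fixed time.*

*(b) If $\sigma[u](\tau)\in L^1$ and $\int_\tau^T\|Du\|_\infty<\infty$, then $\sigma[u]\in C([\tau,T];L^1)$. Suppose also that $u_n\to u$ in $\mathcal U$, $u_n=u$ on $(0,\tau)$, and $\int_\tau^T\|Du_n\|_\infty$ is bounded. Then $\sigma[u_n]\to\sigma[u]$ in $C([\tau,T];L^1)$.*

*(c) Let $\kappa=0$. If $u_n\to u$ in $\mathcal U$ and the fields $B^j[u_n](t)$ are divergence-free and bounded in $L^2$, then $B^j[u](t)$ is divergence-free. If $B^j[u](\tau)\in L^2$ is divergence-free and $\int_\tau^T\|Du\|_\infty<\infty$, then $B^j[u](t)$ is divergence-free for all $t\ge\tau$.*

*Proof.* (a) By (F2) and (F4), $A_n\to A$ in $L^1_{t,a}$. Apply Gronwall's inequality for each label.

(b) The operator norm of $F(t,s)$ is at most $\exp\int_s^t\|Du\|_\infty$. Hence $|\Sigma(t)|+|\Sigma_n(t)|\le C(1+|\Sigma(\tau)|)$ for $t\ge\tau$. Dominated convergence proves both assertions for $\Sigma$, and (F4) transfers them to $\sigma$.

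(c) By (a), the $L^2$ bound and (F4), $B^j[u_n](t)\to B^j[u](t)$ in $L^1$. This proves the first assertion. The second is classical when $u$ is smooth in $x$. In general, mollify $u$ in $x$ on $(\tau,T)$ and use the first assertion. ∎

**Lemma 4.** *Let $u_n$ be bounded in $\mathcal U$, let $t_n\to0$, let $v_n\rightharpoonup u_0$ in $L^2$, and let $d_n\ge0$. Suppose that*
$$\tfrac12\|v_n\|_2^2+\tfrac12\int\operatorname{tr}\sigma[u_n](t_n)+d_n\le\mathcal E_0+o(1).$$
*Then $v_n\to u_0$ in $L^2$, $\sigma[u_n](t_n)\to\sigma_0$ in $L^1$, and $d_n\to0$.*

*Proof.* The function $\int_0^{t_n}(|u_n|+|\nabla u_n|)(s,X_{n,s})\,ds$ has $L^2$ norm $O(\sqrt{t_n})$. Therefore
$$X_{n,t_n}\to\mathrm{id},\qquad\sup_{s,t\le t_n}|F_n(t,s)-I|\to0,\qquad\Sigma_n(t_n)\to\sigma_0\quad\text{in measure}.\tag{2.2}$$
Weak lower semicontinuity and Fatou's lemma now force $\|v_n\|_2\to\|u_0\|_2$, $\int\operatorname{tr}\Sigma_n(t_n)\to\int\operatorname{tr}\sigma_0$ and $d_n\to0$. Since $|\Sigma_n|\le\operatorname{tr}\Sigma_n$, Scheffé's lemma and (F4) finish the proof. ∎

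It is convenient to write the energy balance with an integrating factor. Put
$$\mathcal L[u](t)=\mathrm e^{-2\kappa t}\mathcal E_0+\int_0^t\mathrm e^{-2\kappa(t-s)}\big(\kappa\|u\|_2^2+\kappa d-\nu\|\nabla u\|_2^2\big)ds,$$
$$\operatorname{ex}[u](t)=\tfrac12\|u(t)\|_2^2+\tfrac12\int\operatorname{tr}\sigma[u](t)-\mathcal L[u](t).$$
A direct computation shows that, with $\mathcal W$ as in (1.5),
$$\operatorname{ex}[u]=h\quad\Longrightarrow\quad\mathcal W(t)=h(t)+2\kappa\int_0^th.\tag{2.3}$$

Sections 3–5 prove the following statement.

**Proposition 5.** *Let $h\in C([0,T])$ with $h(0)=0$ and $h>0$ on $(0,T]$. There is $u\in\mathcal U\cap C([0,T];L^2)$ with $u(0)=u_0$ such that $\sigma[u]\in C([0,T];L^1)$, (1.1) holds with $\sigma=\sigma[u]$, and $\operatorname{ex}[u]=h$. If $\kappa=0$, the fields $B^j[u](t)$ are divergence-free.*

## 3. A cut-off on the rate of strain

**Lemma 6.** *Let $\eta\in C([0,T])$ with $0<\eta\le1$ on $(0,T]$. There are a field $u\in\mathcal U\cap C((0,T];L^2)$, with $u(t)\rightharpoonup u_0$ as $t\to0$, and a bounded weak-\* measurable family $S(t)$ of symmetric matrix-valued measures, such that:*

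1. *(1.1) holds with stress $S$;*
2. *$\|u\|_{L^\infty L^2}+\|u\|_{L^2H^1}+\int_0^T\eta\|Du\|_\infty\le C$, with $C$ independent of $\eta$;*
3. *$\frac12\|u(t)\|_2^2+\frac12\int\operatorname{tr}S(t)\le\mathcal L[u](t)+d\,\eta(t)$ for a.e. $t$;*
4. *$S(t)\ge\sigma[u](t)$ for a.e. $t$.*

*Moreover $\sigma[u]\in C((0,T];L^1)$, and if $\kappa=0$ the fields $B^j[u](t)$ are divergence-free.*

*Proof.* **Step 1: approximation.** Let $V_n$ be the space of divergence-free trigonometric polynomials of degree at most $n$, and $P_n$ the orthogonal projection onto it. Choose an even integer $p=p_n$ such that $\|Dv\|_\infty\le2\|Dv\|_p$ on $V_n$. For $u_n\in V_n$ set
$$\Lambda_n=\eta(t)\,\frac{|Du_n|^{p-2}Du_n}{(1+\|Du_n\|_p^p)^{1-1/p}}.$$
Then $\operatorname{tr}\Lambda_n=0$ and
$$\|\Lambda_n\|_1\le\eta,\qquad\int\Lambda_n:Du_n\ge\eta\,\big(\tfrac12\|Du_n\|_\infty-1\big)_+.\tag{3.1}$$
Solve
$$\partial_tu_n-\nu\Delta u_n=P_n\operatorname{div}\big(\sigma[u_n]+\Lambda_n-u_n\otimes u_n\big),\qquad u_n(0)=P_nu_0.$$
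Since $\int\sigma[u_n]:\nabla v=\int\Sigma_n:(\nabla v)\circ X_n$, this is a locally Lipschitz ODE for $(u_n,X_n-\mathrm{id},\Sigma_n)$ in $V_n\times L^\infty\times L^1$.

Test with $u_n$, and add half the integrated trace of the equation for $\Sigma_n$. The terms $\int\sigma[u_n]:\nabla u_n$ cancel. Writing $\mathcal E_n$ for the energy, we obtain
$$\operatorname{ex}[u_n]\le0,\qquad \mathcal E_n(t)+\int_0^t\Big(\nu\|\nabla u_n\|_2^2+\int\Lambda_n:Du_n\Big)\le\mathcal E_0+\kappa d\,t.\tag{3.2}$$
So the solution exists on $[0,T]$ and satisfies the bounds in item 2. Also $\partial_tu_n$ is bounded in $L^\infty H^{-d-1}$. Lemma 4, applied with $d_n=\nu\int_0^{t_n}\|\nabla u_n\|_2^2$ along arbitrary subsequences, gives
$$\lim_{s\to0}\ \sup_n\int_0^s\|\nabla u_n\|_2^2=0.\tag{3.3}$$

**Step 2: the limit.** Along a subsequence, $u_n\to u$ strongly in $L^2_{t,x}$, weakly in $\mathcal U$, and weakly in $L^2$ uniformly in time. Let $S$ be a weak-\* limit of $\sigma[u_n]+\Lambda_n+|\Lambda_n|I$. Items 1–3 follow from the Galerkin equation, (3.1), (3.2) and lower semicontinuity.

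Let $u_\ell$ be a spatial mollification of $u$ with an even kernel. Testing (1.1) with $(u_\ell)_\ell$ and using the symmetry of $S-u\otimes u$ gives
$$\Big|\frac d{dt}\|u_\ell\|_2^2\Big|\le2\nu\|\nabla u\|_2^2+C\|Du\|_\infty.$$
Hence $\|u(t)\|_2$ is continuous on $(0,T]$. Together with weak continuity, this gives $u\in C((0,T];L^2)$.

Since $\Lambda_n+|\Lambda_n|I\ge0$, item 4 will follow once we show that weak limits of $\sigma[u_n]$ dominate $\sigma[u]$.

**Step 3: item 4 for $\kappa=0$.** The fields $B^j[u_n]$ are divergence-free, bounded in $L^\infty L^2$, and solve $\partial_tB+\operatorname{div}(B\otimes u_n-u_n\otimes B)=0$. A weak limit $B$ is therefore divergence-free and solves $\partial_tB+\operatorname{div}(B\otimes u)=(\nabla u)B$ with datum $B_0^j$. By (F3), $B=B^j[u]$. Item 4 follows by convexity.

**Step 4: item 4 for $\kappa>0$.** Fix $0<s\le t$. The maps $X_n(t,s,\cdot)$ are uniformly Lipschitz, by the bound on $\int\eta\|Du_n\|_\infty$. By (F2) they converge uniformly, so their gradients converge weak-\* in $L^\infty$. Using (F4),
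$$F_n(t,s)=\nabla X_n(t,s,\cdot)\circ X_{n,s}\ \overset{*}{\rightharpoonup}\ \nabla X(t,s,\cdot)\circ X_s .$$
The same argument applies to the mollifications $u_\ell$ in place of $u_n$, and for these Lemma 3(a) identifies the limit. Thus $F_n(t,s)\overset*\rightharpoonup F(t,s)$.

We extend this to $s=0$. Because $\kappa>0$, (2.1) and (3.2) give $\int_0^t\|F_n(t,r)\|_2^2\,dr\le C$. The same bound holds for $F$ by lower semicontinuity. From $\partial_rF_n(t,r)=-F_n(t,r)A_n(r)$ we get
$$\|F_n(t,0)-F_n(t,s)\|_1\le C\Big(\int_0^s\|\nabla u_n\|_2^2\Big)^{1/2},$$
and likewise for $F$. By (3.3), $F_n(t,0)\rightharpoonup F(t,0)$ weakly in $L^1$.

For a continuous vector field $\varphi$,
$$\int\varphi\cdot\sigma[u_n](t)\varphi=\mathrm e^{-2\kappa t}\big\|\sigma_0^{1/2}F_n(t,0)^T\varphi(X_{n,t})\big\|_2^2+2\kappa\int_0^t\mathrm e^{-2\kappa(t-s)}\big\|F_n(t,s)^T\varphi(X_{n,t})\big\|_2^2ds.$$
The factors $\varphi(X_{n,t})$ converge boundedly in measure. So the functions inside the norms converge weakly in $L^1$ on every set where $\sigma_0$ is bounded. Lower semicontinuity and Fatou's lemma give
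$$\liminf_n\int\varphi\cdot\sigma[u_n](t)\varphi\ge\int\varphi\cdot\sigma[u](t)\varphi.$$
Integrating against nonnegative functions of $t$ proves item 4.

In both cases, item 4 shows that $\sigma[u](t)\in L^1$ for a.e. $t$. The last assertions now follow from Step 3 and Lemma 3(b),(c). ∎

Call $u\in\mathcal U$ *regular* if $u\in C^\infty((0,T]\times\mathbb T^d)$ and $\sigma[u]\in C((0,T];L^1)$. Fix $h$ as in Proposition 5. A *subsolution* is a pair $(u,R)$ such that:

* $u$ is regular and $u(t)\rightharpoonup u_0$ as $t\to0$;
* $0\le R\in C((0,T];L^1)$;
* (1.1) holds on $(0,T)$ with stress $\sigma[u]+R$;
* $\operatorname{ex}[u]+\frac12\int\operatorname{tr}R<h$ on $(0,T]$.

**Lemma 7.** *A subsolution exists.*

*Proof.* Apply Lemma 6 on $[0,T+1]$, with $\eta\le\varepsilon_0h$ on $[0,T]$ for a small constant $\varepsilon_0$. Below, $C$ is independent of $\eta$.

Take nonnegative $\chi_k\in C_c^\infty(0,T+1)$, $k\ge1$, forming a locally finite partition of unity on $(0,T]$. Let $\rho_k$ be a nonnegative space-time mollifier of scale $\ell_k$, and put
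$$v_k=u+\sum_{j\le k}\chi_j(\rho_j*u-u),\qquad v_0=u.$$
Choose the $\ell_k$ successively so that, for every $t\in(0,T]$, each of the following is at most $2^{-k}\eta(t)$:

* $(\chi_k+|\chi_k'|)(t)\,\|(\rho_k*u-u)(t)\|_2$ and $\|v_k-v_{k-1}\|_{L^2(0,t;H^1)}$;
* $\chi_k(t)\|(\rho_k*f-f)(t)\|_1$ for $f=u\otimes u,\ \sigma[u],\ \mathcal L[u],\ \eta$;
* $\|\sigma[v_k](t)-\sigma[v_{k-1}](t)\|_1$.

This is possible because each quantity vanishes for $t<\min\operatorname{supp}\chi_k$ and tends to zero uniformly in $t$ as $\ell_k\to0$. For the last one, use Lemma 3(b) and item 2 of Lemma 6.

On $(0,T]$ the $v_k$ converge in $\mathcal U$ to the smooth field $v=\sum\chi_k\,\rho_k*u$. Using Lemma 3(a) and Fatou's lemma for the stress, we obtain
$$\|(v-u)(t)\|_2+\|(\sigma[v]-\sigma[u])(t)\|_1+|\mathcal L[v]-\mathcal L[u]|(t)\le C\eta(t).$$
In particular $v(t)\rightharpoonup u_0$ as $t\to0$, and $v$ is regular by Lemma 3(b).

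The mean of $u$ is constant in time and $\sum\chi_k'=0$. Hence $v$ solves (1.1) with stress $\sigma[v]+R_1+E$, where
$$R_1=\sum\chi_k\,\rho_k*(S-\sigma[u])\ge0,$$
$$E=\sum\chi_k\,\rho_k*(\sigma[u]-u\otimes u)-(\sigma[v]-v\otimes v)+\mathcal R\sum\chi_k'(\rho_k*u-u).$$
We have $E\in C((0,T];L^1)$ and $\|E(t)\|_1\le C\eta(t)$. Put $R=R_1+E+|E|I\ge0$. Mollifying item 3 in time gives $\operatorname{ex}[v]+\frac12\int\operatorname{tr}R\le C\eta$. This is less than $h$ if $\varepsilon_0<1/C$. ∎

## 4. Creating stress with two shears

Write $\mathcal N(u)=\partial_tu+\operatorname{div}(u\otimes u)-\nu\Delta u$ and $\|f\|_*=\sup_t\|f(t)\|_1$.

**Proposition 8.** *Let $u$ be regular and $0<t_0<t_1<T$. Let $0\le G\in C([0,T];L^1)$ vanish for $t\le t_1$, and let $\varepsilon>0$. Then there are a smooth divergence-free field $w$ and symmetric fields $\tilde G,E\in C([0,T];L^1)$, all vanishing for $t\le t_0$, such that*
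$$\sup_t\|w(t)\|_{H^1}\le\varepsilon,\tag{4.1}$$
$$\tilde G\ge0,\qquad\|\sigma[u+w]-\sigma[u]-\tilde G\|_*\le\varepsilon,\qquad\sup_t\Big|\int\operatorname{tr}(\tilde G-G)\Big|\le\varepsilon,\tag{4.2}$$
$$\mathcal N(u+w)-\mathcal N(u)=\operatorname{div}(\tilde G-G+E),\qquad\|E\|_*\le\varepsilon.\tag{4.3}$$

The field $u+w$ is again regular, by Lemma 3(b).

*Proof.* Let $Y_t=X(t,t_1,\cdot)$ and $J_t=\nabla Y_t$. Both are smooth for $t\in[t_0,T]$. For fixed $u$, the set of $G$ for which the conclusion holds for every $\varepsilon$ is closed under $\|\cdot\|_*$-limits, since a small change of $G$ can be absorbed in $E$.

**Step 1: one shear.** Take:

* $n\in\mathbb Z^d\setminus\{0\}$ and $e\in\mathbb R^d$ with $e\cdot n=0$;
* a smooth mean-zero function $g$ on $\mathbb R/\mathbb Z$, and a periodic $g_2$ with $g_2''=g$;
* a smooth amplitude $\theta(t,y)$ and a frequency $\lambda\in\mathbb N$.

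Define a phase $\phi$ (mod 1) and vector fields $\xi,b$ by
$$\phi(t,Y_ty)=n\cdot y,\qquad \xi=\nabla\phi,\qquad b(t,Y_ty)=\partial_t\theta(t,y)\,J_t(y)e.$$
Then $(\partial_t+u\cdot\nabla)\phi=0$, $\xi\circ Y_t=J_t^{-T}n$ and $b\cdot\xi=0$. With $\Omega=(b\otimes\xi-\xi\otimes b)/|\xi|^2$, set
$$w=W(n,e,g,\theta,\lambda):=\lambda^{-2}\operatorname{div}\big(g_2(\lambda\phi)\Omega\big)=\lambda^{-1}g_2'(\lambda\phi)\,b+\lambda^{-2}g_2(\lambda\phi)\operatorname{div}\Omega.$$
This field is divergence-free because $\Omega$ is antisymmetric. It has mean zero, and it vanishes at times when $\partial_t\theta\equiv0$. Uniformly as $\lambda\to\infty$,
$$|w|+|(\partial_t+u\cdot\nabla)w|=O(\lambda^{-1}),\qquad w\cdot\xi=O(\lambda^{-2}),\qquad\nabla w=g(\lambda\phi)\,b\otimes\xi+O(\lambda^{-1}).\tag{4.4}$$
Consequently
$$\mathcal N(u+w)-\mathcal N(u)=-\operatorname{div}(2\nu Dw)+O(\lambda^{-1}),\tag{4.5}$$
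where the remainder has mean zero.

Let $Z(t)$ be a trajectory of $u+w$ that agrees with $Y_t(y)$ at some time. Gronwall's inequality and the identity $\frac d{dt}\phi(t,Z)=w\cdot\xi$ give
$$Z(t)=Y_t(y)+O(\lambda^{-1}),\qquad\lambda\phi(t,Z(t))=\lambda n\cdot y+O(\lambda^{-1}).\tag{4.6}$$
So the velocity gradient along $Z$ is
$$\nabla u(t,Y_ty)+g(\lambda n\cdot y)\,\partial_t\theta\,J_t(e\otimes n)J_t^{-1}+O(\lambda^{-1}).$$
Since $(e\otimes n)^2=0$, the propagator along $Z$ is
$$J_t\big[I+g(\lambda n\cdot y)(\theta(t,y)-\theta(s,y))\,e\otimes n\big]J_s^{-1}+O(\lambda^{-1}).\tag{4.7}$$

**Step 2: a rank-one stress.** Suppose that
$$G(t,Y_ty)=\alpha(t,y)^2\,J_te\otimes J_te,$$
where $e\in\mathbb Z^d\setminus\{0\}$, and $\alpha$ is smooth and vanishes for $t\le t_1$. Fix $n\in\mathbb Z^d\setminus\{0\}$ with $n\cdot e=0$, and let $\phi,\xi$ be as in Step 1. Fix a smooth function $\zeta(t)$ equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_1$. Write $\sigma^0(y)=\sigma[u](t_0,Y_{t_0}y)$.

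*The amplitude.* For $m\in\mathbb Z^d$ define the nonnegative integrable function
$$\Gamma(y)=\mathrm e^{2\kappa t_0}\,(J_{t_0}^{-T}m)\cdot\sigma^0\,(J_{t_0}^{-T}m)+2\kappa\int_{t_0}^{t_1}\mathrm e^{2\kappa s}(1-\zeta(s))^2|J_s^{-T}m|^2ds.$$
Any $d$ of the vectors $(1,j,\dots,j^{d-1})$, $j\in\mathbb N$, are linearly independent, and $\sigma^0\ne0$ a.e. Hence, for a.e. $y$, $\Gamma(y)$ vanishes for at most $d-1$ of these choices of $m$.

Given $\varepsilon_1>0$, we can therefore fix $m$, not parallel to $n$, with $|\{\Gamma=0\}|<\varepsilon_1$. For small $r>0$, approximate $\Gamma^{-1/2}1_{\{\Gamma>r\}}$ boundedly and a.e. by smooth functions. This gives a smooth $\beta(y)$ with
$$\|\beta^2\Gamma-1\|_1<\varepsilon_1.$$
Put $\theta=\mathrm e^{\kappa t}\alpha\beta$. Choose $c\in\mathbb R^d$ with $c\cdot m=0$ and $c\cdot n=1$.

*The profiles.* Fix $g_0\in C_c^\infty(0,1)$ with $\int g_0=0$ and $\int g_0^2=1$. Fix $\chi_0\in C_c^\infty(-1,2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[0,1]$.

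For $k\ge2$, let $g$ and $\chi$ be the periodizations of $kg_0(k^4\,\cdot)$ and $\chi_0(k^4\,\cdot)$. Let $\mathbf 1_k$ be the indicator of $\operatorname{supp}\chi$, and put $f=k^2g^2$. Then
$$g\chi=g,\qquad|g|\le Ck\mathbf 1_k,\qquad\int_0^1\mathbf 1_k\le3k^{-4},\qquad\int_0^1f=1.$$
Choose also a smooth periodic mean-zero function $z$ with $|z|\le1$ and $\int_0^1(1-z^2)\le1/k$.

*The perturbation.* Set
$$w=W\big(m,\,c,\,z,\,k\zeta(t)\chi(\lambda n\cdot y),\,\mu\big)+W(n,e,g,\theta,\lambda).$$
The first shear acts during $[t_0,t_1]$ and the second during $[t_1,T]$, so Step 1 applies to each on its own interval.

We let $\mu\to\infty$, then $\lambda\to\infty$, and then $k\to\infty$. Below, $o(1)$ denotes a quantity whose supremum tends to zero under the first two limits, with $k$ fixed. The constants $C$, and those in $O(k)$ and $O(k^3)$, are independent of $k,\lambda,\mu$.

By (4.4), $w=o(1)$ and $|\nabla w|\le Ck\mathbf 1_k(\lambda\phi)+o(1)$. Hence
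$$\sup_t\|w\|_{H^1}\le C/k+o(1).\tag{4.8}$$
By (4.5), $\mathcal N(u+w)-\mathcal N(u)=\operatorname{div}E_1$, where $E_1=-2\nu Dw+\mathcal R(o(1))$. Thus $\|E_1\|_*\le C/k+o(1)$.

*The new stress.* Let $Z_t(y)$ be the trajectory of $u+w$ with $Z_{t_0}(y)=Y_{t_0}(y)$. For fixed $k$ and $\lambda$, (4.6) gives $Z_{t_1}(y)=y+O(\mu^{-1})$. Because $\mu\to\infty$ first, we may replace the label $Z_{t_1}(y)$ by $y$ in the formulas for the second shear, at the cost of $o(1)$. In particular,
$$Z_t=Y_t+o(1),\qquad f(\lambda\phi(t,Z_ty))=f(\lambda n\cdot y)+o(1).\tag{4.9}$$

In the next formulas, $g,\chi,f,\mathbf 1_k$ are evaluated at $\lambda n\cdot y$, and $z$ at $\mu m\cdot y$. By (4.7), for $t_0\le s\le t\le T$ the new propagator is
$$\tilde F(t,s)=J_t\big[I+g\,(\theta(t)-\theta(s))\,e\otimes n\big]\big[I+k\chi z\,(\zeta(t)-\zeta(s))\,c\otimes m\big]J_s^{-1}+o(1).$$
We have $(e\otimes n)(c\otimes m)=e\otimes m$. Since $\theta=0$ before $t_1$ and $\zeta=1$ after $t_1$, we also have $(\theta(t)-\theta(s))(\zeta(t)-\zeta(s))=\theta(t)(1-\zeta(s))$. Therefore
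$$\tilde F(t,s)=J_tJ_s^{-1}+kgz\,\theta(t)(1-\zeta(s))\,J_te\otimes J_s^{-T}m+O(k)\mathbf 1_k+o(1).$$
The second term is $O(k^2)\mathbf 1_k$. Insert this expansion into (2.1), restarted at $t_0$. By the definitions of $\Gamma$ and $\theta$,
$$\sigma[u+w](t,Z_ty)=\sigma[u](t,Y_ty)+fz^2\beta^2\Gamma\;G(t,Y_ty)+\big(O(k^3)\mathbf 1_k+o(1)\big)(1+|\sigma^0|).$$
It follows that, for all $t\ge t_0$,
$$\begin{aligned}&\big|\sigma[u+w](t,Z_ty)-\sigma[u](t,Y_ty)-fG(t,Y_ty)\big|\\&\qquad\le\|G\|_\infty\,f\,\big(|\beta^2\Gamma-1|+1-z^2\big)+\big(Ck^3\mathbf 1_k+o(1)\big)(1+|\sigma^0|).\end{aligned}$$

The right side does not depend on $t$. For bounded periodic $P$ and $\Phi\in L^1$, the Riemann–Lebesgue lemma gives
$$\int P(\lambda n\cdot y)\Phi(y)\,dy\to\int_0^1P\ \int\Phi\qquad(\lambda\to\infty).\tag{4.10}$$
Apply this first to the phase $\mu m\cdot y$ and then to $\lambda n\cdot y$. The integral of the right side above is then at most $\|G\|_\infty\varepsilon_1+C/k+o(1)$.

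Put $\tilde G=f(\lambda\phi)G\ge0$. The maps $Y_t$ and $Z_t$ preserve measure, and $\{\sigma[u](t):t_0\le t\le T\}$ is compact in $L^1$. By (4.9) and (F4),
$$\|\sigma[u+w]-\sigma[u]-\tilde G\|_*\le\|G\|_\infty\varepsilon_1+C/k+o(1).\tag{4.11}$$

*The oscillation.* Since $G\xi=0$,
$$\operatorname{div}(\tilde G-G)=(f(\lambda\phi)-1)\operatorname{div}G.$$
For fixed $k$ the right side is bounded. By (4.10), after the change of variables $x=Y_t(y)$, each of its Fourier coefficients tends to zero uniformly in $t$. So it tends to zero in $C([0,T];H^{-1})$, and $E_2=\mathcal R\operatorname{div}(\tilde G-G)$ satisfies $\|E_2\|_*=o(1)$. In the same way, $\sup_t|\int\operatorname{tr}(\tilde G-G)|=o(1)$.

Take $E=E_1-E_2$. Choose $\varepsilon_1$ small, and then $k$, $\lambda$ and $\mu$ large, in this order. Together with (4.8) and (4.11), this proves (4.1)–(4.3).

**Step 3: general $G$.** Call $G$ *elementary for $u$* if
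$$G(t,Y_ty)=\omega(t)\,1_K(y)\,J_te\otimes J_te,$$
where $K$ is measurable, $e\in\mathbb Z^d\setminus\{0\}$, and $\omega\ge0$ is continuous and vanishes for $t\le t_1$. Step 2 and approximation cover elementary $G$.

Every $G$ in the proposition is a $\|\cdot\|_*$-limit of finite sums of elementary fields. To see this, approximate $J_t^{-1}G(t,Y_t)J_t^{-T}$ piecewise linearly in time and by simple functions in space. Then approximate each positive semidefinite value by a nonnegative combination of matrices $e\otimes e$ with $e\in\mathbb Z^d$.

It remains to treat a sum $G_1+\dots+G_L$ of elementary fields, which we do by induction on $L$. Apply the inductive hypothesis to the first $L-1$ terms with accuracy $\varepsilon'$. This gives a regular field $u'$, and $u'\to u$ in $\mathcal U$ as $\varepsilon'\to0$. By (F2) and Lemma 3(a),
$$\sup_t\big(\operatorname{dist}(Y'_t,Y_t)+|J_t'-J_t|\big)\to0\quad\text{in measure}.$$
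Let $\omega,K,e$ describe $G_L$. Put $K'=K\cap\{\sup_t|J_t'-J_t|\le1\}$ and
$$G_L'(t,Y_t'y)=\omega(t)\,1_{K'}(y)\,J'_te\otimes J'_te.$$
This field is elementary for $u'$, and $\|G_L'-G_L\|_*\to0$ by bounded convergence and (F4).

Fix $\varepsilon'$ small, and apply the elementary case to $u'$ and $G_L'$. Add the two triples $(w,\tilde G,E)$, absorbing $G_L-G_L'$ into $E$. This completes the induction. ∎

## 5. Proof of Proposition 5

For a subsolution $(u,R)$, put $\gamma_u=h-\operatorname{ex}[u]$. This function is continuous on $(0,T]$, and $\gamma_u>\frac12\int\operatorname{tr}R\ge0$.

**Lemma 9.** *Let $(u,R)$ be a subsolution, $\tau\in(0,T)$ and $\varepsilon>0$. There is a subsolution $(u',R')$ such that $u'=u$ near $t=0$, $\sup_t\|u'-u\|_{H^1}\le\varepsilon$, and on $[\tau,T]$*
$$\gamma_{u'}\le\tfrac12\gamma_u,\qquad\|\sigma[u']-\sigma[u]\|_1\le3\gamma_u.$$

*Proof.* Define $r(t)>0$ by $\frac12\int\operatorname{tr}(R+rI)=\gamma_u$. Let $t_0=\tau/4$ and $t_1=\tau/2$. Let $\omega(t)\in[0,1]$ be continuous, equal to $0$ for $t\le t_1$ and to $1$ for $t\ge\tau$. Apply Proposition 8, with accuracy $\varepsilon'\le\varepsilon$, to
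$$G=\omega\,(R+\tfrac34rI).$$
Put
$$u'=u+w,\qquad E'=E-(\sigma[u']-\sigma[u]-\tilde G),\qquad R'=(1-\omega)R+E'+|E'|I.$$
By (4.3), $u'$ solves (1.1) with stress $\sigma[u']+R-G+E'$. This differs from $\sigma[u']+R'$ by a multiple of $I$, and $R'\ge0$.

By (4.1)–(4.3),
$$\operatorname{ex}[u']=\operatorname{ex}[u]+\tfrac12\int\operatorname{tr}G+O(\varepsilon')1_{\{t>t_0\}},\qquad\|E'\|_1\le2\varepsilon'1_{\{t>t_0\}}.$$
Therefore
$$\operatorname{ex}[u']+\tfrac12\int\operatorname{tr}R'\le h-\tfrac d8r+O(\varepsilon')1_{\{t>t_0\}}.$$
On $[\tau,T]$ we have $\frac34\gamma_u\le\frac12\int\operatorname{tr}G\le\gamma_u$. Using $\|\tilde G\|_1\le\int\operatorname{tr}\tilde G$, we get there
$$\gamma_{u'}\le\tfrac14\gamma_u+O(\varepsilon'),\qquad\|\sigma[u']-\sigma[u]\|_1\le2\gamma_u+O(\varepsilon').$$
Both $r$ and $\gamma_u$ have positive minima on $[t_0,T]$, so a small $\varepsilon'$ proves the lemma. ∎

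Start from the subsolution of Lemma 7, and apply Lemma 9 repeatedly with $\tau=2^{-i}T$ and $\varepsilon=2^{-i}$. This gives subsolutions $(u_i,R_i)$.

The velocity increments are summable in $C([0,T];H^1)$ and vanish at $t=0$. So $u_i\to u$ in $\mathcal U$, where $u\in C((0,T];H^1)$ and $u(t)\rightharpoonup u_0$ as $t\to0$.

On each interval $[\tau,T]$, the functions $\gamma_{u_i}$ eventually decay geometrically. Hence $R_i\to0$ and $\sigma[u_i]$ converges in $C([\tau,T];L^1)$. By Lemma 3(a) and (F4), the limit is $\sigma[u]$. Thus (1.1) holds with stress $\sigma[u]$, and $\operatorname{ex}[u]=h$ on $(0,T]$. Since $h(0)=0$, Lemma 4 gives strong continuity of $u$ and $\sigma[u]$ at $t=0$.

Finally, let $\kappa=0$. The field $u$ was obtained from that of Lemma 6 by two kinds of operation:

* modifications away from $t=0$ that keep $\|Du\|_\infty$ locally integrable on $(0,T]$;
* limits in $\mathcal U$ along which the stress is bounded in $L^1$ at each time.

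By Lemma 3(c), both preserve $\operatorname{div}B^j=0$. ∎

## 6. Proofs of the theorems

### Theorem 1 for (1.3) and (1.4)

Apply Proposition 5 successively on the intervals $[i,i+1]$, with
$$h(t)=\int_i^t\mathrm e^{-2\kappa(t-s)}\,d\delta(s).$$
The final state on each interval is an admissible datum for the next. Since $h(t)+2\kappa\int_i^th=\delta(t)-\delta(i)$, (2.3) gives $\mathcal W=\delta$.

Equation (1.3) holds along a.e. path by (2.1), and (F3) gives its renormalized form.

If $\kappa=0$, the fields $B^j[u](t,X_t)$ are continuous in $t$ for a.e. label, and $\sum_j\|B^j[u](t)\|_2^2=\int\operatorname{tr}\sigma(t)$ is continuous. With (F4), this gives $B^j[u]\in C([0,\infty);L^2)$. Then $(\nabla u)B^j[u]$ is locally integrable, and (F3) gives (1.4). ∎

### Theorem 1 for (1.2)

Finite relative entropy implies that $\sigma_0=\int q\otimes q\,\psi_0\,dq$ belongs to $L^1$. Let $u$ be the velocity just constructed for (1.3) with data $(u_0,\sigma_0)$.

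For a.e. label $a$, consider the linear stochastic equation
$$dQ=(A(t,a)-\kappa I)Q\,dt+\sqrt{2\kappa}\,d\mathsf W,$$
where $\mathsf W$ is a Brownian motion and $Q_0$ is independent of it, with density $\psi_0(a,\cdot)$. The density $\Psi(t,a,\cdot)$ of $Q_t$ is the image under $\mathrm e^{-\kappa t}F(t,0)$ of $P_t$, the convolution of $\psi_0(a,\cdot)$ with the centred Gaussian of covariance
$$C_t=2\kappa\int_0^t\mathrm e^{2\kappa s}F(s,0)^{-1}F(s,0)^{-T}ds.\tag{6.1}$$

Define $\psi(t,X_t(a),q)=\Psi(t,a,q)$. Then $\psi\ge0$ and $\int\psi\,dq=1$. By (2.1), $\int q\otimes q\,\psi\,dq=\sigma[u]$. Dominated convergence and (F4) give $\psi\in C([0,\infty);L^1)$.

For a compactly supported smooth $\varphi$, apply Itô's formula to $\varphi(t,X_t(a),Q_t)$, take expectations, and integrate in $a$. This gives (1.2) in distributions. All terms are integrable, because $\int\psi\,dq=1$ and $u,\nabla u\in L^2_{\rm loc}$.

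It remains to identify (1.6) with (1.5). This is the entropy cancellation of [1], carried out on each particle path. Fix $a$, and put
$$H(t)=\int\Psi\log(\Psi/M),\qquad\mathcal I(t)=\int\Psi\,|\nabla_q\log(\Psi/M)|^2=\int\frac{|\nabla_q\Psi|^2}{\Psi}-2d+\operatorname{tr}\Sigma.$$
For $t>0$, de Bruijn's identity for Gaussian convolutions of densities with finite second moment gives
$$\frac d{dt}\int P_t\log P_t=-\frac12\int\frac{\nabla P_t\cdot\dot C_t\nabla P_t}{P_t}.$$
Since $\det F=1$, a change of variables turns this into
$$\frac d{dt}\int\Psi\log\Psi=\kappa d-\kappa\int\frac{|\nabla_q\Psi|^2}\Psi=-\kappa\mathcal I+\kappa(\operatorname{tr}\Sigma-d).$$
The entropy is continuous at $t=0$. Indeed, Jensen's inequality gives $\int P_t\log P_t\le\int\psi_0\log\psi_0$, relative entropy is lower semicontinuous, and the second moments converge.

As $H=\int\Psi\log\Psi+\frac12\operatorname{tr}\Sigma+\text{const}$, we obtain
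$$H(t)-H(0)+\kappa\int_0^t\mathcal I=\tfrac12\operatorname{tr}\Sigma(t)-\tfrac12\operatorname{tr}\sigma_0+\kappa\int_0^t(\operatorname{tr}\Sigma-d).$$
The right side and $H(0)$ are integrable in $a$, and $H,\mathcal I\ge0$. Integrating in $a$ shows that every term of (1.6) is finite and that (1.6) equals (1.5). ∎

### Theorem 2(a)

Consider all the solutions constructed above, from the given datum, with $\delta(t)\le t$. By the energy balance they are bounded in $L^2(0,1;H^1)$, and $\partial_tu$ is bounded in $L^\infty(0,1;H^{-d-1})$. By Lemma 4,
$$(u(t),\sigma(t))\to(u_0,\sigma_0)\quad\text{in }L^2\times L^1\text{ as }t\to0,$$
uniformly over this family. There are three cases.

* *$u_0$ is not constant.* Poincaré's inequality gives $\|\nabla u(t)\|_2\ge c$ for small $t$.
* *$u_0$ is constant and $\operatorname{div}\sigma_0$ is not a gradient.* Choose a smooth, divergence-free, mean-zero $\varphi$ with $\int\sigma_0:\nabla\varphi=-1$. By (1.1), $\frac d{dt}\int u\cdot\varphi\to1$ uniformly as $t\to0$. Hence $\|\nabla u(t)\|_2\ge ct$ for small $t$.
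* *$u_0$ is constant and $\operatorname{div}\sigma_0$ is a gradient.* Then $u\equiv u_0$, with the stress (2.1), gives a solution with $\mathcal W=0$.

In the first two cases, $\int_0^t\|\nabla u\|_2^2\ge c\min(t,t_*)^3$, where $c,t_*>0$ are independent of $\delta$. Apply Theorem 1 with $\delta(t)\le\min\{t,\ \vartheta\nu c\min(t,t_*)^3\}$. ∎

### Theorem 2(b)

Take any admissible datum and a small $\tau>0$. Apply Proposition 5 on $[0,2\tau]$ with
$$h(t)=t\ \text{ on }[0,\tau],\qquad h(t)=\tau\,\mathrm e^{-(2\kappa+1)(t-\tau)}\ \text{ on }[\tau,2\tau].$$
For (1.2), construct $\psi$ from $u$ as above. By (2.3), $\mathcal W$ is strictly decreasing on $[\tau,2\tau]$.

Continue the solution from time $2\tau$ by Theorem 1, with any $\delta<\mathcal W(\tau)-\mathcal W(2\tau)$. Every such continuation has $\mathcal W(t)\le\mathcal W(\tau)$ for all $t\ge\tau$, and different $\delta$ give different continuations. So the state at time $\tau$ is an admissible datum with infinitely many solutions satisfying the Leray–Hopf inequality.

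As $\tau\to0$, this state converges to the original datum. For $u$ and $\sigma$ this is Lemma 4. For $B^j$ it follows from (2.2), (F4) and the convergence of norms. For $\psi$ it follows from (2.2), (6.1), (F4) and dominated convergence. ∎

### Theorem 2(c)

We argue as in [1, Section 7]. The Gaussian logarithmic Sobolev inequality gives $\mathcal I\ge2H$. The mean of $u$ stays zero, so $\|\nabla u\|_2^2\ge4\pi^2\|u\|_2^2$.

By Theorem 1, $\mathcal F-\delta$ is locally absolutely continuous, with derivative at most $-\gamma\mathcal F$. Hence
$$\mathcal F(t)\le\mathrm e^{-\gamma t}\Big(\mathcal F(0)+\int_0^t\mathrm e^{\gamma s}\,d\delta(s)\Big).$$
Choose $\delta$ with $\int_0^\infty\mathrm e^{\gamma s}\,d\delta(s)\le\varepsilon$. ∎
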